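\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\il}{\langle}
\newcommand{\ir}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\eq}{\mathrm{eq}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}{Condition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\allowdisplaybreaks

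\begin{document}

\title{Large Deviation Asymptotics for Kac's Particle System\\ for the Landau--Coulomb Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $n$ velocities in $\R^3$ that exchange momentum and energy through grazing Coulomb collisions, each pair being driven by a small Brownian noise of its own. This is Kac's model for the homogeneous Landau equation. We prove a full large deviation principle for the empirical measure process, on any finite time interval and however fast the short range cutoff is removed. The rate function is the one predicted by Feliachi and Bouchet. It is the value of a control problem whose control is a function of two velocities, and the lower bound holds at every path of finite cost. We also show that all such paths conserve energy and obey an exact entropy balance. The proofs combine a stochastic control representation for the pair noises with a smoothing kernel that respects the collision geometry and vanishes to second order at the Coulomb singularity.
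\end{abstract}

\section{Introduction}

The subject of this paper is the stochastic particle system behind the Landau equation of plasma physics. The velocities $V_1,\ldots,V_n\in\R^3$ solve the Stratonovich equations
\begin{equation}\label{eq:sys}
dV_i=\sqrt{\frac2n}\sum_{j\ne i}\alpha_n(V_i-V_j)\,(\circ\, dB_{ij})\times(V_i-V_j),\qquad
\mu^n(t)=\frac1n\sum_{i=1}^n\delta_{V_i(t)},\quad t\in[0,T].
\end{equation}
Here $\{B_{ij}\}_{i<j}$ are independent three dimensional Brownian motions, $B_{ji}=B_{ij}$, and $\alpha_n(z)=(|z|^2+\eta_n^2)^{-3/4}$ with a cutoff $\eta_n\to0$. Total momentum and energy are conserved. The associated mean field equation is the homogeneous Landau equation with Coulomb interaction,
\begin{equation}\label{eq:landau}
\partial_tf(v)=\nabla\cdot\int_{\R^3}\frac{\Pi(v-v_*)}{|v-v_*|}\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\,dv_*,
\end{equation}
where $\Pi(z)$ is the orthogonal projection onto $z^\perp$. We ask for the exponential rate of the probability that $\mu^n$ follows a path which does not solve \eqref{eq:landau}.

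A simpler setting suggests the form of the answer. For independent Brownian particles, the cost of a path $f$ of measures is the least value of $\frac12\int\!\!\int|u|^2\,df_t\,dt$ over controls $u$ with $\partial_tf=\frac12\Delta f-\nabla\cdot(uf)$; see \cite{DG}. Budhiraja and Conroy \cite{BC}, building on \cite{BD,BDF}, studied what happens when all particles also share a small noise. Their method gives each source of noise its own control, and reads off from the scaling of the costs which controls survive in the limit. A shared noise of intensity $n^{-1/2}$ is critical, and it leaves a nonrandom control in the rate function.

In \eqref{eq:sys} every noise has this critical intensity, but it is shared by just two particles. Giving $B_{ij}$ the drift $U_{ij}/\sqrt{2n}$ changes the drifts of $V_i$ and $V_j$ by an amount of order $1/n$, at a cost of order $1/n$. Summing over pairs produces an effect of order one at a cost of order $n$. One therefore expects speed $n$, a limiting control $U(t,v,v_*)$, and the cost
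\begin{equation}\label{eq:costintro}
\frac18\int_0^T\!\!\iint|U(t,v,v_*)|^2\,f_t(dv)f_t(dv_*)\,dt .
\end{equation}
Theorem \ref{thm:main} confirms this. The Hamiltonian corresponding to \eqref{eq:costintro} was obtained by formal arguments by Feliachi and Bouchet \cite{FB}.

The model \eqref{eq:sys} has been studied mainly at the level of the law of large numbers. See \cite{KL,MPS} for its formulation, \cite{Car,FG} for Maxwellian molecules and hard potentials, and \cite{FW,Tab} for propagation of chaos in the Coulomb case. The last two works rest on the monotonicity of the Fisher information found by Guillen and Silvestre \cite{GS}. That monotonicity does not survive the addition of a control. We are not aware of an earlier rigorous large deviation principle for \eqref{eq:sys}.

Results for related models show where the difficulty lies. For Boltzmann collisions, upper bounds go back to L\'eonard \cite{Leo95}, and Rezakhanlou \cite{Rez} proved lower bounds at regular paths. Heydecker \cite{Hey} showed that the expected rate function of Kac's jump process is incorrect because of paths that do not conserve energy; see also \cite{BBBC}. For diffusions with additive noise, the full principle in \cite{HHMT} requires a potential less singular than the logarithm. For Riesz potentials $|x|^{-s}$ with $0<s<d-2$, the lower bound in \cite{HC} holds on a restricted class of paths. A main obstacle in such problems is to approximate an arbitrary path of finite cost by regular paths without raising the cost. A similar regularization problem appears in the gradient flow theory of the Landau equation in \cite{CDDW}, which assumes additional integrability and does not reach the Coulomb case.

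We now describe the proof. The upper bound follows the scheme of \cite{BDF,BC}. We represent probabilities through controlled systems, form occupation measures that carry the controls, and pass to weak limits. We do so locally around a given path, as in \cite{Mar}. The singular drift is handled by an energy estimate of the kind introduced in \cite{KOV}. For the lower bound at a regular path $g$, part of the control is used to make the collisions reversible with respect to $g_t^{\otimes n}$. What is left is a smooth transport, to which Yau's relative entropy method \cite{Yau} applies; compare \cite{JW}. This replaces the weak uniqueness argument of \cite{BC}.

The main new step is the approximation result, Proposition \ref{prop:approx}. A collision rotates $v-v_*$, and Gaussian convolution commutes with these rotations. This classical fact was used by Erbar \cite{Erb} to regularize Boltzmann fluxes. It does not suffice here, because the Coulomb weight $|v-v_*|^{-3}$ is not locally integrable and its reciprocal vanishes on the diagonal. We subtract from the Gaussian kernel a term that the collisions cannot detect. The remaining kernel vanishes to second order on the diagonal, which compensates for both the weight and its reciprocal.

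Section \ref{sec:main} states the results. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, except for the approximation result, which is proved in Section \ref{sec:approx}. Section \ref{sec:cor} treats energy conservation and the entropy balance.

\subsection{Notation and Conventions}

The space $\sP(\R^3)$ of probability measures carries the weak topology, and $\sK\doteq\sC([0,T]:\sP(\R^3))$ carries the uniform topology. We write $\il\varphi,\nu\ir=\int\varphi\,d\nu$, denote relative entropy by $R(\cdot\|\cdot)$, and identify measures with their densities. A \emph{rate function} has compact level sets. We say that $\{\mu^n\}$ satisfies the large deviation principle (LDP) with speed $n$ and rate function $I$ if, for all Borel sets $A\subset\sK$,
\[
-\inf_{A^\circ}I\le\liminf_{n\to\infty}\frac1n\log P(\mu^n\in A)\le\limsup_{n\to\infty}\frac1n\log P(\mu^n\in A)\le-\inf_{\bar A}I .
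\]

For $y=(v,v_*)\in\R^6$ put $z=v-v_*$, $c=(v+v_*)/2$ and $\bar y=(v_*,v)$. A function of $y$ is \emph{symmetric} if it is unchanged by $y\mapsto\bar y$. The set $\{z=0\}$ is the \emph{diagonal}. Let
\[
L\doteq z\times(\nabla_v-\nabla_{v_*}),\qquad L\cdot\zeta\doteq\sum_{k=1}^3L^k\zeta_k,\qquad\alpha(z)\doteq|z|^{-3/2}.
\]
The components $L^k$ are divergence free vector fields that rotate $z$ and fix $c$. They commute with $y\mapsto\bar y$, and they annihilate every function of $(c,|z|)$, in particular $\alpha$, $\alpha_n$ and $|y|^2$. We write $L_{ij}$ for $L$ acting in the variables $(v_i,v_j)$.

For $\varphi:\R^3\to\R$ let $\varphi^+(y)=\varphi(v)+\varphi(v_*)$, and set
\[
\Lambda\varphi\doteq\alpha L\varphi^+,\qquad\Lambda_n\varphi\doteq\alpha_nL\varphi^+,
\]
with $\Lambda\varphi=0$ on the diagonal. If $\varphi$ is smooth with bounded first and second derivatives, then $\Lambda\varphi$ is continuous and
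\begin{equation}\label{eq:Lam}
|\Lambda_n\varphi|\le|\Lambda\varphi|\le C\min\{|z|^{1/2},|z|^{-1/2}\},\qquad\Lambda_n\varphi\to\Lambda\varphi\ \text{ uniformly}.
\end{equation}

\section{Main Results}\label{sec:main}

\subsection{The Particle System}

Fix $T<\infty$ and any sequence $\eta_n\in(0,1]$ with $\eta_n\to0$. The process $V=(V_1,\ldots,V_n)$ in \eqref{eq:sys} has generator
\[
\sL_n=\frac1n\sum_{i<j}\alpha_n(v_i-v_j)^2\,L_{ij}\cdot L_{ij}.
\]
Its coefficients are smooth and $|V(t)|$ is constant, so \eqref{eq:sys} has a unique global strong solution. We make the following assumption on the initial velocities.

\begin{condition}\label{cond:init}
$V_1(0),\ldots,V_n(0)$ are iid and independent of $\{B_{ij}\}$. Their common density $m$ satisfies, for some $c_1\in[1,\infty)$,
\[
c_1^{-1}e^{-c_1|v|^2}\le m(v)\le c_1e^{-|v|^2/c_1},\qquad v\in\R^3 .
\]
\end{condition}

Thus $m\le c_2M$ for some centered Maxwellian density $M$ and some $c_2<\infty$. We fix $M$ and $c_2$ from now on.

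\subsection{The Large Deviation Principle}

For $f\in\sK$ let $F_t=f_t\otimes f_t$ and $F(dt\,dy)=F_t(dy)\,dt$, and let $\|\cdot\|_F$ be the norm of $L^2(F:\R^3)$. Let $\sD$ be the set of $f\in\sK$ with $\sup_t\il|v|^2,f_t\ir<\infty$ for which there is an $S\in L^2(F:\R^3)$ such that
\begin{equation}\label{eq:S}
\int L\cdot\zeta\,dF=-\int|z|^{3/2}\,\zeta\cdot S\,dF,\qquad\zeta\in\sC_c^\infty([0,T]\times\R^6:\R^3).
\end{equation}
We take $S=0$ on the diagonal. Then $S$ is unique and symmetric. For smooth positive $f$ we have $S=\Lambda\log f$, and $\frac12\|S\|_F^2$ is the usual entropy dissipation of \eqref{eq:landau}, integrated in time.

For $f\in\sD$, let $\sU(f)$ be the set of controls $U\in L^2(F:\R^3)$ such that, for all $\varphi\in\sC_c^\infty([0,T]\times\R^3)$,
\begin{equation}\label{eq:ctrl}
\il\varphi_T,f_T\ir-\il\varphi_0,f_0\ir-\int_0^T\il\partial_t\varphi_t,f_t\ir\,dt=\frac12\int\Lambda\varphi\cdot(U-S)\,dF .
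\end{equation}
When $U=0$, this is Villani's H-solution formulation \cite{Vil} of \eqref{eq:landau}. Define
\begin{equation}\label{eq:rate}
I(f)\doteq R(f_0\|m)+\inf_{U\in\sU(f)}\frac18\|U\|_F^2,\qquad f\in\sD,
\end{equation}
with $\inf\emptyset=\infty$, and let $I=\infty$ outside $\sD$.

\begin{theorem}\label{thm:main}
Suppose that Condition \ref{cond:init} holds and $\eta_n\to0$. Then $I$ is a rate function, and $\{\mu^n\}$ satisfies the LDP on $\sK$ with speed $n$ and rate function $I$.
\end{theorem}

\begin{remark}
By Hilbert space duality, the infimum in \eqref{eq:rate} is the supremum over $\varphi$ of the left side of \eqref{eq:ctrl} minus $\int_0^TH(f_t,\varphi_t)\,dt$, where
\[
H(f_t,\varphi_t)=-\frac12\int\Lambda\varphi_t\cdot S_t\,dF_t+\frac12\int\frac{|\Pi(z)(\nabla\varphi_t(v)-\nabla\varphi_t(v_*))|^2}{|z|}\,dF_t .
\]
The first term is the Landau collision operator tested against $\varphi_t$. Up to physical constants, $H$ is the Hamiltonian of \cite{FB}.
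\end{remark}

\begin{remark}
The cutoff can also be removed before $n$ is sent to infinity. For fixed $n$, Lemma \ref{lem:tight} shows that the laws of $\mu^n$ are tight as the cutoff tends to $0$. Let $\Pi^n$ be any limit point. Given $\Phi\in\sC_b(\sK)$, choose $\eta_n\le1/n$ so that $\log Ee^{-n\Phi(\mu^n)}$ is within $1$ of $\log\int e^{-n\Phi}d\Pi^n$. Theorem \ref{thm:main} then gives the Laplace principle for $\{\Pi^n\}$, and hence the LDP, with the same rate function $I$.
\end{remark}

The proof also shows that the energy anomaly of \cite{Hey,BBBC} does not occur for Coulomb collisions.

\begin{corollary}\label{cor:entropy}
Let $I(f)<\infty$ and $U\in\sU(f)$. Then $\il|v|^2,f_t\ir$ does not depend on $t$, and
\[
\int f_T\log f_T\,dv-\int f_0\log f_0\,dv=\frac12\int(U-S)\cdot S\,dF .
\]
In particular, every H-solution of \eqref{eq:landau} in $\sD$ with finite initial entropy satisfies the H-theorem with equality.
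\end{corollary}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $P^n$ be the law of $(V(0),\{B_{ij}\})$ on the canonical space, and regard $V$ and $\mu^n$ as functions on this space. Let $P^n_\eq$ be the corresponding law with $m$ replaced by $M$, so that $P^n\le c_2^nP^n_\eq$.

We use the control representation of \cite{BD,BC} in its relative entropy form. Part (a) below is due to F\"ollmer \cite{Fol} (see also \cite{Leo12}), and part (b) is Girsanov's theorem.

\begin{theorem}\label{thm:rep}
\begin{enumerate}[(a)]
\item Let $R(Q\|P^n)<\infty$, and let $Q_0$ be the law of $V(0)$ under $Q$. There are progressively measurable processes $U_{ij}=U_{ji}$ such that $B_{ij}-(2n)^{-1/2}\int_0^\cdot U_{ij}\,dt$, $i<j$, are independent Brownian motions under $Q$, and
\begin{equation}\label{eq:rep}
R(Q\|P^n)=R(Q_0\|m^{\otimes n})+\frac1{4n}\sum_{i<j}E_Q\int_0^T|U_{ij}(t)|^2\,dt .
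\end{equation}
\item Every $Q_0$ of finite relative entropy, together with bounded measurable feedback controls $U_{ij}(t,V(t))$, arises from such a $Q$.
\end{enumerate}
\end{theorem}

Under $Q$, It\^o's formula for $V$ holds with $\sL_n$ replaced by
\begin{equation}\label{eq:cgen}
\sL_n+\frac1n\sum_{i<j}\alpha_n(v_i-v_j)\,U_{ij}(t)\cdot L_{ij}.
\end{equation}
We will also use two elementary facts, valid for probability measures $P,Q$ and events $A$:
\begin{equation}\label{eq:entineq}
R\big(P(\cdot|A)\,\|\,P\big)=-\log P(A),\qquad Q(A)\log\frac1{P(A)}\le R(Q\|P)+\log2 .
\end{equation}

All diffusions below have coefficients that are smooth in space and piecewise smooth in time, and they preserve $|V|$. Their Feynman--Kac functions are therefore smooth in space and solve the backward equation classically. To integrate by parts against such a function, we insert a compactly supported function of $|V|^2$, which commutes with every $L_{ij}$, and remove it at the end.

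In particular, the semigroup of $\sL_n$ preserves $\sC_c^\infty$, on which $\sL_n$ is symmetric in $L^2(M^{\otimes n})$. Hence $V$ is stationary and reversible under $P^n_\eq$.

\subsection{Exponential Tightness}

\begin{lemma}\label{lem:tight}
For every $b<\infty$ there is a compact set $\sK_b\subset\sK$, not depending on the cutoff, such that $P^n(\mu^n\notin\sK_b)\le e^{-bn}$ for all $n\ge2$.
\end{lemma}

\begin{proof}
It suffices to prove this under $P^n_\eq$. We use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Fix $\varphi\in\sC_c^\infty(\R^3)$ and let $\xi_t=\il\varphi,\mu^n(t)\ir$. Let $N$ and $\hat N$ be the martingale parts of $\xi_t$ and of $\xi_{T-t}$, each in the filtration of the corresponding velocity process. By reversibility the two drifts are the same function of $V$, so
\[
2(\xi_t-\xi_s)=(N_t-N_s)-(\hat N_{T-s}-\hat N_{T-t}).
\]
Both quadratic variations grow at the rate $2n^{-3}\sum_{i<j}|\Lambda_n\varphi(V_i,V_j)|^2$, which is at most $C/n$ by \eqref{eq:Lam}. The exponential martingale inequality gives, for $\delta\in(0,1)$ and $a>0$,
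\[
P^n_\eq\Big(\sup_{|t-s|\le\delta}|\xi_t-\xi_s|>a\Big)\le\frac C\delta\exp\Big(-\frac{na^2}{C\delta}\Big).
\]
Take a sequence $\varphi_l\in\sC_c^\infty$ that is dense in $\sC_0(\R^3)$. For $\varphi=\varphi_l$ and $a=1/j$, choose $\delta_{l,j}$ so that this bound is at most $2^{-l-j-1}e^{-bn}$ for all $n$. By conservation of energy and Chebyshev's inequality, there is an $A$ with $P^n_\eq(\sup_t\il|v|^2,\mu^n(t)\ir>A)\le e^{-bn}/2$ for all $n$. The paths that satisfy this energy bound and all of these continuity bounds form a compact set, by the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Upper Bound}

\begin{lemma}\label{lem:liminf}
Suppose that, along some subsequence, $R(Q^n\|P^n)\le bn$ and $\mu^n\to f\in\sK$ in $Q^n$-probability. Then $I(f)\le b$.
\end{lemma}

\begin{proof}
Let $U_{ij}$ be the controls associated with $Q^n$. Define the occupation measure $F^n$ on $[0,T]\times\R^6$, and $U^n\in L^2(F^n:\R^3)$, by
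\begin{align*}
\int\psi\,dF^n&=\frac1{n(n-1)}\sum_{i\ne j}E_{Q^n}\int_0^T\psi(t,V_i,V_j)\,dt,\\
\int\psi\,U^n\,dF^n&=\frac1{n(n-1)}\sum_{i\ne j}E_{Q^n}\int_0^T\psi(t,V_i,V_j)\,U_{ij}\,dt .
\end{align*}
Then $F^n\to F$ weakly. By \eqref{eq:rep}, superadditivity and convexity of relative entropy, and Jensen's inequality,
\begin{equation}\label{eq:costn}
R\big(E_{Q^n}\mu^n(0)\,\|\,m\big)+\frac{n-1}{8n}\|U^n\|_{F^n}^2\le b .
\end{equation}
Since $m$ has Gaussian tails, this bounds $E_{Q^n}\il|v|^2,\mu^n(0)\ir$ uniformly in $n$. Conservation of energy and Fatou's lemma give $\sup_t\il|v|^2,f_t\ir<\infty$.

We next bound the dissipation. For a symmetric $\zeta\in\sC_c^\infty([0,T]\times\R^6:\R^3)$ put
\[
\sV_t=\frac1n\sum_{i<j}\big(\alpha_nL\cdot\zeta-|\zeta|^2\big)(t,v_i,v_j),\qquad
u(t,x)=E\Big[e^{\int_t^T\sV_s(V(s))\,ds}\,\Big|\,V(t)=x\Big],
\]
where the expectation refers to the uncontrolled dynamics. Then $\partial_tu+\sL_nu+\sV u=0$. Integrating by parts against $\pi=\chi(|x|^2)M^{\otimes n}$, with $\chi\ge0$ smooth and compactly supported, gives
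\[
\frac12\frac d{dt}\int u^2\,d\pi=\frac1n\sum_{i<j}\int\big|\alpha_nL_{ij}u+\zeta(t,v_i,v_j)\,u\big|^2\,d\pi\ge0 .
\]
Letting $\chi\uparrow1$ we obtain $\int u(0,\cdot)^2dM^{\otimes n}\le1$. Therefore $\exp\int_0^T\sV_t\,dt$ has mean at most $1$ under $P^n_\eq$. By the Donsker--Varadhan inequality,
\[
\frac{n-1}2\int\big(\alpha_nL\cdot\zeta-|\zeta|^2\big)\,dF^n\le R(Q^n\|P^n_\eq)\le(b+\log c_2)\,n .
\]
Replacing $\zeta$ by its multiples shows that $|\int\alpha_nL\cdot\zeta\,dF^n|\le C\|\zeta\|_{F^n}$, with $C$ independent of $n$. Since $F^n$ is symmetric, the same bound holds for nonsymmetric $\zeta$. The Riesz representation theorem yields $S^n$ with $\|S^n\|_{F^n}\le C$ and
\begin{equation}\label{eq:Sn}
\int\alpha_nL\cdot\zeta\,dF^n=-\int\zeta\cdot S^n\,dF^n .
\end{equation}

Let $\varphi\in\sC_c^\infty([0,T]\times\R^3)$. For fixed $n$, both $\Lambda_n\varphi$ and $\alpha_nL\cdot\Lambda_n\varphi$ are bounded. Cutting off with a function of $|y|^2$, we see that \eqref{eq:Sn} holds for $\zeta=\Lambda_n\varphi$. It\^o's formula with the generator \eqref{eq:cgen} now gives
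\begin{equation}\label{eq:ctrln}
E_{Q^n}\Big[\il\varphi_T,\mu^n(T)\ir-\il\varphi_0,\mu^n(0)\ir-\int_0^T\il\partial_t\varphi_t,\mu^n(t)\ir\,dt\Big]
=\frac{n-1}{2n}\int\Lambda_n\varphi\cdot(U^n-S^n)\,dF^n .
\end{equation}

Since $F^n\to F$ and the $L^2$ norms are bounded, there is a further subsequence along which $U^nF^n\to UF$ and $S^nF^n\to SF$ against bounded continuous functions. Moreover $\|U\|_F\le\liminf\|U^n\|_{F^n}$ and $\|S\|_F\le C$ (cf.\ \cite[Theorem 5.4.4]{AGS}).

Apply \eqref{eq:Sn} to $\zeta/\alpha_n$. Since $\alpha_n^{-1}\to|z|^{3/2}$ locally uniformly, we obtain \eqref{eq:S}, so $f\in\sD$. By \eqref{eq:Lam}, equation \eqref{eq:ctrln} converges to \eqref{eq:ctrl}; the values of $S$ on the diagonal play no role in either equation. Thus $U\in\sU(f)$, and $I(f)\le b$ follows from \eqref{eq:costn} by lower semicontinuity.
\end{proof}

Let $\mathbb B(f,\delta)$ be the open ball in a metric for $\sK$. We claim that
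\begin{equation}\label{eq:ub}
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log P^n\big(\mu^n\in\mathbb B(f,\delta)\big)\le-I(f),\qquad f\in\sK .
\end{equation}
If not, there are $b<I(f)$, $n_k\to\infty$ and $\delta_k\to0$ with $P^{n_k}(\mu^{n_k}\in\mathbb B(f,\delta_k))\ge e^{-bn_k}$. Condition $P^{n_k}$ on this event. By \eqref{eq:entineq} and Lemma \ref{lem:liminf} we get $I(f)\le b$, a contradiction.

\subsection{Lower Bound}

Let $k(v)=\exp(-\sqrt{1+|v|^2})$. We call $(g,J)$ a \emph{regular pair} if the following hold for some positive constants $a$ and $C_j$, $j\ge0$.
\begin{enumerate}[(R1)]
\item Each $g_t$ is a smooth probability density with $g_t\ge ak$ and $|\nabla^jg_t|\le C_jk$.
\item Each $J_t:\R^6\to\R^3$ is smooth and symmetric with $|\nabla^jJ_t(y)|\le C_je^{-a|y|^2}$, and $t\mapsto J_t$ is constant on each interval of a finite partition of $[0,T]$.
\item $g_t(v)=g_0(v)-\int_0^t\int L\cdot J_s(v,v_*)\,dv_*\,ds$.
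\end{enumerate}
With $G_t=g_t\otimes g_t$, the cost of the pair is
\begin{equation}\label{eq:paircost}
\sJ(g,J)\doteq\frac18\int_0^T\!\!\int\frac{|\alpha LG+\alpha^{-1}J|^2}{G}\,dy\,dt .
\end{equation}

\begin{lemma}\label{lem:lbreg}
If $(g,J)$ is a regular pair and $O\subset\sK$ is an open set containing $g$, then
\[
\liminf_{n\to\infty}\frac1n\log P^n(\mu^n\in O)\ge-R(g_0\|m)-\sJ(g,J).
\]
\end{lemma}

\begin{proof}
Let $Q^n$ be given by Theorem \ref{thm:rep}(b), with initial law $g_0^{\otimes n}$ and controls $U_{ij}=U^{(n)}(t,V_i,V_j)$, where
\[
U^{(n)}=\Lambda_n\log g+\alpha_n^{-1}J/G .
\]
By (R1), the first two derivatives of $\log g_t$ are bounded. So, by \eqref{eq:Lam} and (R2), the functions $U^{(n)}$ are uniformly bounded and converge uniformly to $(\alpha LG+\alpha^{-1}J)/G$, which is continuous in $y$. In particular $R(Q^n\|P^n)\le Cn$.

Put $p_t=g_t^{\otimes n}$. The controlled generator \eqref{eq:cgen} is
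\[
\sG_tu=\frac1n\sum_{i<j}\Big[\frac1{p_t}L_{ij}\cdot\big(\alpha_n^2\,p_tL_{ij}u\big)+\frac{J_t}{G_t}(v_i,v_j)\cdot L_{ij}u\Big].
\]
The first part, which contains all the singular coefficients, leaves $p_t$ invariant. Let $q_t=(L\cdot J_t)/G_t$. This function is bounded, continuous in $y$, symmetric, and zero on the diagonal. By (R3), $\partial_t\log g_t(v)=-\int q_t(v,v_*)g_t(v_*)\,dv_*$, and also $\int q_tG_t\,dy=0$. Hence the adjoint of $\sG_t$ with respect to Lebesgue measure satisfies $\sG_t^*p_t-\partial_tp_t=\Psi_tp_t$, where
\[
\Psi_t=-\frac1n\sum_{i<j}q_t(v_i,v_j)-\sum_i\partial_t\log g_t(v_i)
=-\frac n2\int q_t\;d\Big(\frac1n\sum_i\delta_{v_i}-g_t\Big)^{\otimes2}.
\]

Fix $t$ and a bounded smooth $\Theta:\R^{3n}\to\R$. Let $u$ be the Feynman--Kac solution of $\partial_su+\sG_su-\Psi_su=0$ on $[0,t]$ with $u(t)=e^\Theta$. Then $\int u(s)p_s$ is constant in $s$, which means that
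\[
E_{Q^n}\exp\Big(\Theta(V(t))-\int_0^t\Psi_s(V(s))\,ds\Big)=\int e^\Theta p_t .
\]
Let $h_n(t)$ be the relative entropy of the $Q^n$-law of $V(t)$ with respect to $p_t$. Apply Jensen's inequality to the last display and take the supremum over $\Theta$. Then use the Donsker--Varadhan inequality with $\theta=1/(1+\|q\|_\infty)$. The result is
\[
h_n(t)\le\int_0^tE_{Q^n}\Psi_s(V(s))\,ds\le\frac1\theta\int_0^t\big(h_n(s)+n\,e_n(s)\big)\,ds,\qquad
e_n(s)\doteq\frac1n\log\int e^{\theta\Psi_s}p_s .
\]
The functions $e_n$ are uniformly bounded. By the theorems of Sanov and Varadhan,
\[
\lim_{n\to\infty}e_n(s)=\sup_{\nu\in\sP(\R^3)}\Big\{-\frac\theta2\int q_s\,d(\nu-g_s)^{\otimes2}-R(\nu\|g_s)\Big\}=0,
\]
because Pinsker's inequality bounds the first term by $\theta\|q\|_\infty R(\nu\|g_s)$. Gronwall's inequality gives $h_n(t)/n\to0$ for every $t$.

Sanov's theorem for $p_t$ and \eqref{eq:entineq} now show that $\mu^n(t)\to g_t$ in $Q^n$-probability. By Lemma \ref{lem:tight} and \eqref{eq:entineq}, the laws of $\mu^n$ under $Q^n$ are tight on $\sK$. Therefore $\mu^n\to g$ in $\sK$ in probability, and $Q^n(\mu^n\in O)\to1$. It follows from \eqref{eq:rep} that $R(Q^n\|P^n)/n\to R(g_0\|m)+\sJ(g,J)$. One more application of \eqref{eq:entineq} proves the lemma.
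\end{proof}

The following result, proved in Section \ref{sec:approx}, carries the lower bound to all paths.

\begin{proposition}\label{prop:approx}
Let $f\in\sD$, $R(f_0\|m)<\infty$ and $U\in\sU(f)$. There are regular pairs $(g^j,J^j)$ with $g^j\to f$ in $\sK$ and
\[
\limsup_{j\to\infty}\big[R(g^j_0\|m)+\sJ(g^j,J^j)\big]\le R(f_0\|m)+\frac18\|U\|_F^2 .
\]
\end{proposition}

Together, Lemma \ref{lem:lbreg} and Proposition \ref{prop:approx} give
\begin{equation}\label{eq:lb}
\liminf_{n\to\infty}\frac1n\log P^n\big(\mu^n\in\mathbb B(f,\delta)\big)\ge-I(f),\qquad f\in\sK,\ \delta>0 .
\end{equation}

\subsection{Rate Function Property}

By \eqref{eq:ub} and \eqref{eq:lb}, the upper and lower exponential rates of shrinking balls around $f$ both converge to $-I(f)$. This implies that $I$ is lower semicontinuous and that the weak LDP holds with $I$ \cite[Theorem 4.1.11]{DZ}. Exponential tightness (Lemma \ref{lem:tight}) upgrades the weak LDP to the full LDP and shows that $I$ has compact level sets \cite[Lemma 1.2.18]{DZ}. This proves Theorem \ref{thm:main}. \hfill\qed

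\section{Proof of Proposition \ref{prop:approx}}\label{sec:approx}

Symmetrizing $U$ and setting it to zero on the diagonal preserves \eqref{eq:ctrl} and does not increase $\|U\|_F$. We assume this has been done, and put $w=U-S$. Since $f$ is continuous in time, \eqref{eq:ctrl} gives
\begin{equation}\label{eq:cont}
\il\varphi,f_t-f_0\ir=\frac12\int_0^t\!\!\int\Lambda\varphi\cdot w_s\,dF_s\,ds,\qquad\varphi\in\sC_c^\infty(\R^3),\ t\in[0,T].
\end{equation}
We will truncate velocities at a radius $r$, smooth at a scale $\eps$, and average in time over intervals of length $2^{-l}T$. The limits are taken in the order $l\to\infty$, $r\to\infty$, $\eps\to0$.

\subsection{The Smoothing Kernel}

Let $\gamma_\eps$ be the centered Gaussian density on $\R^3$ with covariance $\eps^2\mathrm{Id}$, and let $\Gamma=\gamma_\eps\otimes\gamma_\eps$. Write $(c',z')$ for the coordinates of a second point $y'\in\R^6$. Since $|y-y'|^2=2|c-c'|^2+|z-z'|^2/2$,
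\[
\Gamma^s(y,y')\doteq\frac{\Gamma(y-y')+\Gamma(\bar y-y')}2=\Gamma^0(y,y')\cosh\frac{z\cdot z'}{2\eps^2},
\]
where
\[
\Gamma^0(y,y')\doteq\frac1{(2\pi\eps^2)^3}\exp\Big(-\frac{|c-c'|^2}{\eps^2}-\frac{|z|^2+|z'|^2}{4\eps^2}\Big).
\]
The kernel we use is
\[
K\doteq\Gamma^s-\Gamma^0=\vartheta\,\Gamma^s,\qquad\vartheta\doteq1-\operatorname{sech}\frac{z\cdot z'}{2\eps^2}\in[0,1).
\]
It is symmetric in $y$ and in $y'$ separately. The function $\Gamma^0$ depends on $z$ and $z'$ only through their lengths, and $K$ is unchanged when $z$ and $z'$ are rotated together. Hence
\begin{equation}\label{eq:Kcomm}
L_y\Gamma^0=0,\qquad L_y\Gamma^s=L_yK=-L_{y'}K .
\end{equation}
Convolution with $\Gamma$ commutes with $L$, and $L\varphi^+$ is symmetric. So for $\varphi\in\sC_c^\infty(\R^3)$,
\begin{equation}\label{eq:Kphi}
L(\gamma_\eps*\varphi)^+(y')=\int\Gamma^s(y,y')\,L\varphi^+(y)\,dy=\int K(y,y')\,L\varphi^+(y)\,dy ,
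\end{equation}
where the last step uses $L_y\Gamma^0=0$. Thus $K$ can replace the Gaussian kernel in all expressions involving $L$. Its advantage is the following estimate, which is false without the factor $\vartheta^2$.

\begin{lemma}\label{lem:kernel}
Let $\varrho=(|z|/|z'|)^{3/2}$. There is an absolute constant $C$ such that, whenever $z'\ne0$,
\[
\kappa_\eps(z')\doteq\int\Gamma^s(y,y')\,\vartheta^2\big[(\varrho-1)^2+(\varrho^{-1}-1)^2\big]\,dy\le C\min\Big\{1,\frac{\eps^2}{|z'|^2}\Big\}.
\]
\end{lemma}

\begin{proof}
Put $x=z'/(\sqrt2\eps)$ and $\hat z=x+\xi$, with $\xi$ a standard Gaussian vector. Then $\kappa_\eps(z')=EY$, where $Y$ is $\vartheta^2[(\varrho-1)^2+(\varrho^{-1}-1)^2]$ evaluated at $\vartheta=1-\operatorname{sech}(\hat z\cdot x)$ and $\varrho=(|\hat z|/|x|)^{3/2}$. Since $1-\operatorname{sech}u\le u^2/2$,
\begin{equation}\label{eq:Y}
Y\le C|\hat z|^4|x|^4(1+\varrho^2+\varrho^{-2})=C\big(|\hat z|^4|x|^4+|\hat z|^7|x|+|\hat z||x|^7\big).
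\end{equation}
This proves the claim for $|x|\le1$. Let $|x|>1$. On $\{|\xi|\le|x|/2\}$ we have $|\varrho^{\pm1}-1|\le C|\xi|/|x|$, so this event contributes at most $C|x|^{-2}$. On its complement, \eqref{eq:Y} gives $Y\le C|\xi|^8$, so the contribution is at most $CE|\xi|^{10}/|x|^2$.
\end{proof}

\subsection{Truncation of Large Velocities}

Fix a smooth $\psi:\R^3\to[0,1]$ that equals $1$ on $\{|v|\le1\}$ and vanishes on $\{|v|\ge2\}$. For $r\ge2$ let
\[
\chi(v)=\psi(v/r)^2,\qquad X(y)=\chi(v)\chi(v_*),\qquad F^r=XF .
\]
By \eqref{eq:S} and the product rule, for a.e.\ $t$ and all smooth $\zeta:\R^6\to\R$,
\begin{equation}\label{eq:Sr}
\int L\zeta\,dF^r_t=-\int|z|^{3/2}\zeta\,S^r_t\,dF^r_t,\qquad S^r\doteq S+\frac{\alpha LX}X .
\end{equation}
The function $\sqrt X$ is smooth and symmetric, and $|L\sqrt X|\le Cr^{-1}|z|\min\{|z|,1\}$. Therefore
\begin{equation}\label{eq:Serr}
\|S^r-S\|_{F^r}^2\le4\int\alpha^2|L\sqrt X|^2\,dF\le Cr^{-2}.
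\end{equation}

The truncated path $\chi f$ satisfies \eqref{eq:cont} only up to the error
\[
E_t(\varphi)\doteq\il\varphi,\chi f_t-\chi f_0\ir-\frac12\int_0^t\!\!\int\Lambda\varphi\cdot w_s\,dF^r_s\,ds .
\]
For smooth $\varphi$ put $[\varphi](v)=\max_{j\le2}\sup_{|x-v|\le1}|\nabla^j\varphi(x)|$.

\begin{lemma}\label{lem:err}
There are compactly supported finite measures $\lambda_r$ on $\R^3$ such that $|E_t(\varphi)|\le C\il[\varphi],\lambda_r\ir$ for all $t$ and all smooth $\varphi$, and $\il1+|v|^2,\lambda_r\ir\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:cont} applied to $\chi\varphi$, we have $E_t(\varphi)=\frac12\int_0^t\int(\Lambda(\chi\varphi)-X\Lambda\varphi)\cdot w_s\,dF_s\,ds$. Here
\[
\Lambda(\chi\varphi)-X\Lambda\varphi=\alpha\,z\times\big(\Theta(y)-\Theta(\bar y)\big),\qquad
\Theta(y)\doteq\varphi(v)\nabla\chi(v)+\chi(v)(1-\chi(v_*))\nabla\varphi(v).
\]
Let $\beta(y)=1_{\{|v|\le3r\}}\big(r^{-1}1_{\{|v|\ge r\}}+1_{\{|v_*|\ge r/2\}}\big)$.

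If $|z|\ge1$, we use $\alpha|z|\le1$ and $|\Theta(y)|\le C[\varphi](v)\beta(y)$. If $|z|<1$, the mean value theorem gives $|\Theta(y)-\Theta(\bar y)|\le C|z|\,[\varphi](v)$, and $\alpha|z|^2\le1$. In this case the difference vanishes unless $\max\{|v|,|v_*|\}>r$ and $\min\{|v|,|v_*|\}<2r$, and these inequalities force $\beta(y)\ge1$. In both cases,
\[
|\Lambda(\chi\varphi)-X\Lambda\varphi|\le C\big([\varphi](v)\beta(y)+[\varphi](v_*)\beta(\bar y)\big).
\]
Since $|w|F$ is symmetric, the first claim holds with $\lambda_r(A)=\int1_A(v)\beta|w|\,dF$.

For the second claim, note that
\[
(1+|v|^2)^2\beta^2\le C(1+|v|^2)\big(1_{\{|v|\ge r\}}+|v_*|^21_{\{|v_*|\ge r/2\}}\big).
\]
Since $\sup_t\il|v|^2,f_t\ir<\infty$, the $F$-integral of the right side tends to $0$ by dominated convergence. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Construction of the Approximations}

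Define
\[
g^\circ_t=\gamma_\eps*(\chi f_t),\qquad
\tilde J_t(y)=\int K(y,y')\,\alpha(z')\,w_t(y')\,F^r_t(dy'),\qquad
e_t(x)=E_t\big(\gamma_\eps(x-\cdot)\big).
\]
For $y'$ in the support of $X$, each $y$-derivative of $K=\Gamma^0(\cosh(z\cdot z'/2\eps^2)-1)$ is bounded by a multiple of $|z'|^2e^{-a|y|^2}$, for some $a=a(\eps)>0$. So $\tilde J_t$ is smooth and symmetric, and
\begin{equation}\label{eq:Jbd}
|\nabla^j\tilde J_t(y)|\le C_{j,\eps,r}\,\ell(t)\,e^{-a|y|^2},\qquad\ell(t)\doteq\|w_t\|_{L^2(F_t)},\quad\ell\in L^2[0,T].
\end{equation}
By \eqref{eq:Kphi}, for $\varphi\in\sC_c^\infty(\R^3)$,
\[
\frac12\int\Lambda(\gamma_\eps*\varphi)\cdot w_t\,dF^r_t=\frac12\int L\varphi^+\cdot\tilde J_t\,dy=-\int\varphi(v)\,L\cdot\tilde J_t\,dy .
\]
It follows that
\begin{equation}\label{eq:gcirc}
g^\circ_t-e_t=g^\circ_0-\int_0^t\!\!\int L\cdot\tilde J_s\,dv_*\,ds .
\end{equation}

We absorb the error $e_t$ by adding a small positive background. Lemma \ref{lem:err} gives $|\nabla^je_t|\le C_{j,\eps}\,k*\lambda_r$, with constants that do not depend on $r$. Choose $C_\eps$ so large that
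\[
h\doteq k*\big(C_\eps\lambda_r+r^{-1}\delta_0\big)
\]
satisfies $|e_t|,|\nabla e_t|\le h/2$, and put $h_t=h-e_t$. Since $|\nabla k|\le k$,
\begin{equation}\label{eq:h}
\tfrac12h\le h_t\le\tfrac32h,\qquad|\nabla h_t|\le2h,\qquad\|h\|_\infty\le C\|h\|_1,\qquad\lim_{r\to\infty}\il1+|v|^2,h\ir=0 .
\end{equation}
Let $\tilde g_t=g^\circ_t+h_t$. By \eqref{eq:gcirc}, its mass $Z=\il\chi,f_0\ir+\|h\|_1$ does not depend on $t$, and $Z\to1$ as $r\to\infty$. Set
\[
g=\tilde g/Z,\qquad J=\tilde J/Z .
\]
This pair satisfies (R3) by \eqref{eq:gcirc}. It satisfies (R1) because $\chi f_t$ and $\lambda_r$ are supported in a fixed compact set and $h\ge k/r$. By \eqref{eq:h} and the uniform second moment bound on $f$, we have $g\to f$ in $\sK$ as $r\to\infty$ and then $\eps\to0$.

To obtain (R2), let $J^{(l)}$ be the average of $J$ over each dyadic interval of length $2^{-l}T$. Let $g^{(l)}$ be the linear interpolation of $g$ between the endpoints of these intervals. By \eqref{eq:Jbd}, $(g^{(l)},J^{(l)})$ is a regular pair, with the same constants in (R1) for all $l$, and $g^{(l)}_0=g_0$.

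As $l\to\infty$, we have $g^{(l)}\to g$ in $\sK$, $(g^{(l)},\nabla g^{(l)})\to(g,\nabla g)$ pointwise, and $J^{(l)}\to J$ a.e. The integrands in \eqref{eq:paircost} are dominated by a multiple of $(1+\ell^*(t)^2)k(v)k(v_*)$, where $\ell^*\in L^2[0,T]$ is the maximal function of $\ell$. Hence $\sJ(g^{(l)},J^{(l)})\to\sJ(g,J)$, the latter being defined by \eqref{eq:paircost} as well. It remains to estimate $\sJ(g,J)$ and $R(g_0\|m)$.

\subsection{Convergence of the Costs}

Write $\tilde g\otimes\tilde g=G^\circ+G'$, where $G^\circ_t=g^\circ_t\otimes g^\circ_t$ and $G'_t=g^\circ_t\otimes h_t+h_t\otimes\tilde g_t$. Put
\[
A\doteq\alpha LG^\circ+Z\alpha^{-1}\tilde J .
\]
Subadditivity of $(\xi,s)\mapsto|\xi|^2/s$ gives
\begin{equation}\label{eq:split}
8Z^2\sJ(g,J)=\iint\frac{|A+\alpha LG'|^2}{G^\circ+G'}\,dy\,dt\le\iint\frac{|A|^2}{G^\circ}\,dy\,dt+\iint\frac{\alpha^2|LG'|^2}{G'}\,dy\,dt .
\end{equation}

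Consider the second term. Let $\sI(p)=\int|\nabla p|^2/p$ and $\|p\|_*=\|p\|_1+\|p\|_\infty$. Since $\alpha^2|z|^2=|z|^{-1}$ and $\||\cdot|^{-1}*p\|_\infty\le C\|p\|_*$, positive functions $p,p'$ satisfy
\[
\int\frac{\alpha^2|L(p\otimes p')|^2}{p\otimes p'}\,dy\le C\big(\sI(p)\|p'\|_*+\sI(p')\|p\|_*\big).
\]
We have $\sI(g^\circ_t)\le3\eps^{-2}$, and $\|g^\circ_t\|_*$ is bounded in terms of $\eps$. By \eqref{eq:h}, $\sI(h_t)+\|h_t\|_*\le C\|h\|_1$. Using subadditivity again, we see that the second term in \eqref{eq:split} tends to $0$ as $r\to\infty$ for fixed $\eps$.

Now consider the first term. By symmetry of $F^r_t$, we have $G^\circ_t(y)=\int\Gamma^s(y,y')F^r_t(dy')$. By \eqref{eq:Kcomm} and \eqref{eq:Sr}, for a.e.\ $t$,
\[
LG^\circ_t(y)=-\int L_{y'}K(y,y')\,F^r_t(dy')=\int K(y,y')\,|z'|^{3/2}S^r_t(y')\,F^r_t(dy').
\]
Therefore
\[
A_t(y)=\int_{\{z'\ne0\}}\Gamma^s(y,y')\,\vartheta\,\big[Z\varrho\,w_t(y')+\varrho^{-1}S^r_t(y')\big]\,F^r_t(dy').
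\]
The Cauchy--Schwarz inequality gives
\[
\frac{|A_t(y)|^2}{G^\circ_t(y)}\le\int_{\{z'\ne0\}}\Gamma^s(y,y')\,\vartheta^2\,\big|Z\varrho\,w_t+\varrho^{-1}S^r_t\big|^2\,F^r_t(dy').
\]
Write the vector on the right as $(Zw+S^r)+(\varrho-1)Zw+(\varrho^{-1}-1)S^r$, and integrate over $y$ and $t$. Since $\int\Gamma^s\,dy=1$ and $\vartheta\le1$, Minkowski's inequality yields
\[
\Big(\iint\frac{|A|^2}{G^\circ}\,dy\,dt\Big)^{1/2}\le\|Zw+S^r\|_{F^r}+Z\|\sqrt{\kappa_\eps}\,w\|_{F^r}+\|\sqrt{\kappa_\eps}\,S^r\|_{F^r},
\]
where we set $\kappa_\eps(0)=0$. By \eqref{eq:Serr} and the boundedness of $\kappa_\eps$, the right side converges as $r\to\infty$ to
\[
\|U\|_F+\|\sqrt{\kappa_\eps}\,w\|_F+\|\sqrt{\kappa_\eps}\,S\|_F .
\]
By Lemma \ref{lem:kernel} and dominated convergence, the last two terms vanish as $\eps\to0$. We have shown that
\begin{equation}\label{eq:costconv}
\limsup_{\eps\to0}\limsup_{r\to\infty}\sJ(g,J)\le\frac18\|U\|_F^2 .
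\end{equation}

Finally we treat the initial cost. Since $R(f_0\|m)<\infty$, Condition \ref{cond:init} shows that $f_0$ has a density with $f_0\log f_0\in L^1$. The functional $\sH(p)=\int p\log(p/\|p\|_1)$ is subadditive and does not increase under convolution with $\gamma_\eps$. Since $e_0=0$,
\[
Z\int g_0\log g_0=\sH(g^\circ_0+h)\le\sH(\chi f_0)+\|h\|_1\log\frac{\|h\|_\infty}{\|h\|_1}.
\]
By \eqref{eq:h} and dominated convergence, the limit superior of the right side as $r\to\infty$ is at most $\int f_0\log f_0$. Also, $g_0\to f_0$ in $L^1((1+|v|^2)\,dv)$ as $r\to\infty$ and then $\eps\to0$, while $|\log m|\le C(1+|v|^2)$. Hence
\begin{equation}\label{eq:initconv}
\limsup_{\eps\to0}\limsup_{r\to\infty}R(g_0\|m)\le R(f_0\|m).
\end{equation}
The proposition follows from \eqref{eq:costconv} and \eqref{eq:initconv} by a diagonal choice of $(l,r,\eps)$. \hfill\qed

\section{Proof of Corollary \ref{cor:entropy}}\label{sec:cor}

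We keep the notation of Section \ref{sec:approx}. Since $L|y|^2=0$, equation \eqref{eq:gcirc} shows that
\[
\il|v|^2,\tilde g_t\ir=\il|v|^2+3\eps^2,\chi f_t\ir+\il|v|^2,h_t\ir
\]
does not depend on $t$. Letting $r\to\infty$ and using \eqref{eq:h} proves that $f$ conserves energy.

For the entropy balance, note that (R3) gives
\[
R(g_T\|M)-R(g_0\|M)=\frac12\iint\frac{LG\cdot J}G\,dy\,dt .
\]
Equivalently,
\begin{equation}\label{eq:balance}
R(g_T\|M)+\frac18\iint\frac{|\alpha^{-1}J-\alpha LG|^2}G\,dy\,dt=R(g_0\|M)+\sJ(g,J).
\end{equation}
Let $\zeta$ be a smooth symmetric vector field with compact support away from the diagonal. The double integral in \eqref{eq:balance} is at least
\[
\iint\big[2\zeta\cdot(\alpha^{-1}J-\alpha LG)-|\zeta|^2G\big]\,dy\,dt .
\]
We let $r\to\infty$ and then $\eps\to0$ in this expression. Integration by parts and \eqref{eq:S} show that $\iint\zeta\cdot\alpha LG\,dy\,dt\to\int\zeta\cdot S\,dF$. Moreover,
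\[
\iint\zeta\cdot\alpha^{-1}J\,dy\,dt=\frac1Z\int\Big(\int K(y,y')\,\varrho\,\zeta_t(y)\,dy\Big)\cdot w_t(y')\,F^r(dt\,dy').
\]
The inner integral is uniformly bounded by Lemma \ref{lem:kernel}, and it tends to $\zeta_t(y')$ when $z'\ne0$. So the left side converges to $\int\zeta\cdot w\,dF$.

Now take the supremum over $\zeta$. Use lower semicontinuity of $R(\cdot\|M)$, together with \eqref{eq:costconv} and \eqref{eq:initconv}; the latter also holds with $M$ in place of $m$. Then \eqref{eq:balance} becomes
\[
R(f_T\|M)+\frac18\|w-S\|_F^2\le R(f_0\|M)+\frac18\|w+S\|_F^2 .
\]
In particular $R(f_T\|M)<\infty$, so the same inequality applies to the path $t\mapsto f_{T-t}$. Time reversal exchanges $f_0$ with $f_T$ and replaces $w$ by $-w$, which gives the opposite inequality. Therefore $R(f_T\|M)-R(f_0\|M)=\frac12\int w\cdot S\,dF$. Since energy is conserved, this is the asserted identity. \hfill\qed

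\end{document}
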